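\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\title{Embedded minimal hypersurfaces with many ends\\ and no Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

L. Hauswirth and F. Pacard \cite{HP} showed that handles can be
inserted in Riemann's minimal surfaces, and obtained in this way
properly embedded minimal surfaces of finite positive genus with two
limit ends. Their work belongs to the general problem of deciding
which topological types can be embedded as complete minimal surfaces.
In $\R^3$, the known obstructions say that ends have to be paid for
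with genus.
\begin{enumerate}
\item[(a)] By a theorem of F. J. L\'opez and A. Ros \cite{LR}, an
embedded surface of finite total curvature and genus zero has at most
two ends.
\item[(b)] D. Hoffman and W. H. Meeks have conjectured that an embedded
surface of finite total curvature and genus $g$ has at most $g+2$ ends.
W. H. Meeks, J. P\'erez and A. Ros \cite{MPR3} have proved that the
number of ends is bounded in terms of $g$.
\item[(c)] The same authors \cite{MPR1} have proved that a properly
embedded surface of finite genus cannot have exactly one limit end.
\end{enumerate}

Much less is known about minimal hypersurfaces of $\R^{n+1}$ when
$n\geq 3$. R. Schoen's characterization of the catenoid by its two ends
\cite{Sch} holds in all dimensions, and O. Chodosh and M. Gianocca
\cite{CG} have recently characterized it by its index. S. Fakhi and
F. Pacard \cite{FP} have constructed immersed examples with many ends,
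and S. Kaabachi and F. Pacard \cite{KP} have found the analogue of
Riemann's surfaces. A. Coutant \cite{Cou} has obtained embedded examples
by joining parallel hyperplanes with small catenoids centered at points,
as M. Traizet \cite{Tra} did in $\R^3$. Non proper examples are due to
S. Aryan and A. D. McWeeney \cite{AM}.

\medskip

An embedded minimal hypersurface of finite total curvature is
compactified by adding one point at each end. The role of the genus is
then usually given to the first Betti number of this closed manifold, as
in the index estimates of C. Li \cite{Li}. To our knowledge, it has not
been decided whether (a), (b) and (c) survive in this setting. We show
that all three fail, even if all the Betti numbers and the fundamental
group are taken into account.

\begin{theorem}
\label{th:1}
Assume that $n\geq 5$.
\begin{enumerate}
\item[(i)] For every $q\geq 3$, there is a complete, connected, properly
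embedded minimal hypersurface of $\R^{n+1}$ with finite total curvature
and $q$ ends, whose compactification is a simply connected rational
homology sphere.
\item[(ii)] There is a connected, properly embedded minimal hypersurface
$M \subset \R^{n+1}$ with exactly one limit end, which is simply
connected and satisfies $H_i(M;\Q)=0$ for $0<i<n-1$. There is also one
with exactly two limit ends.
\end{enumerate}
\end{theorem}

In $\R^5$ we obtain a weaker statement, which still rules out any bound
on the number of ends in terms of the first Betti number.

\begin{theorem}
\label{th:2}
For every $q \geq 3$, there is a complete, simply connected, properly
embedded minimal hypersurface of $\R^5$ with finite total curvature and
$q$ ends. There are also simply connected, properly embedded minimal
hypersurfaces of $\R^5$ with exactly one and with exactly two limit ends.
\end{theorem}

Here is the mechanism behind these results. An $n$-dimensional catenoid
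lies in a slab, so one can stack copies of it along a common axis,
leaving thin gaps between the slabs. The distance between two facing
sheets is a decreasing function $g$ of the distance $\rho$ to the axis.
A single small neck centered at a point could only be in equilibrium at
a critical point of $g$, and there is none. We use instead a neck which
is spread along a $k$-dimensional submanifold $\rho\,Y$ and whose cross
section is a catenoid of dimension $m=n-k$. Its cost in volume is
proportional to $g(\rho)^m\rho^k$, and this function does have a
critical point. Since $Y$ is connected, the neck creates no loop. If $Y$
is the Veronese projective plane, it creates no rational homology at all.

\medskip

Connected sums along submanifolds have been used for other equations,
see for example the work of L. Mazzieri \cite{Maz} on scalar curvature.
The weighted spaces and the reduction to a balancing condition follow
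the scheme which is usual in \cite{FP}, \cite{KP}, \cite{Tra}. What is
new is the equilibrium just described and the choice of $Y$.

\medskip

The limits of these results should be stated plainly. They say nothing
about the Hoffman--Meeks conjecture in $\R^3$, nor about $\R^4$. Also,
the integral homology of our examples has $2$-torsion which grows with
$q$. We do not know whether the standard sphere with three or more
punctures can be embedded with finite total curvature when $n \geq 3$.

\medskip

Section 2 collects what we need about catenoids. In Section 3, we build
approximate solutions out of a stack of catenoids and of necks along an
orbit. Their Jacobi operator is inverted in Section 4, with bounds which
do not depend on the number of ends. In Section 5, we perturb them and
solve the balancing condition. The topology is determined in Section 6,
where the two theorems are proved. The mean curvature of a neck is
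computed in the Appendix.

\section{Higher dimensional catenoids}

For $d\geq 3$ and $r\geq 1$, set
\[
w_d(r):=\int_r^\infty \frac{ds}{\sqrt{s^{2d-2}-1}}
=\frac{r^{2-d}}{d-2}+{\mathcal O}(r^{4-3d}),\qquad T_d:=w_d(1).
\]
The $d$-dimensional catenoid is the minimal hypersurface
\[
C_d:=\{(\xi,t)\in\R^d\times\R \;:\; |\xi| \geq 1,\quad |t|=T_d-w_d(|\xi|)\}.
\]
It lies in the slab $|t|<T_d$ and is asymptotic to the two boundary
hyperplanes. We write $r=|\xi|$. The unit normal which points away from
the axis is
\[
N=(r^{-d}\,\xi,\;N_t),\qquad N_t=\mp\sqrt{1-r^{2-2d}}\quad\mbox{when}\quad\pm t\geq0 .
\]
The Jacobi operator is ${\mathbb L}_{C_d}=\Delta_{C_d}+d(d-1)\,r^{-2d}$.
The following fact is well known.

\begin{lemma}
\label{le:jac}
A solution of ${\mathbb L}_{C_d}\,\phi=0$ which tends to $0$ at both
ends is of the form $\phi=r^{-d}\,\xi\cdot a$ with $a\in\R^d$.
\end{lemma}

\begin{proof}
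Decompose $\phi$ into spherical harmonics. In degree $0$, the solutions
are spanned by $N_t$, whose limits at the two ends are $-1$ and $1$, and
by $N\cdot(\xi,t)$, whose two limits are equal to $-T_d$. No nontrivial
combination tends to $0$ at both ends.

In degree $j\geq1$, a radial coefficient $f$ solves
${\mathbb L}_{C_d}f=j(j+d-2)\,r^{-2}f$. The indicial roots at infinity
are $j$ and $2-d-j$, hence $f={\mathcal O}(r^{2-d-j})$. Horizontal
translations show that $p=r^{1-d}$ is a positive solution for $j=1$.
Therefore
\[
\mbox{div}\left(p^2\,\nabla (f/p)\right)=\big(j(j+d-2)-(d-1)\big)\,r^{-2}\,p^2\,(f/p).
\]
If $j\geq2$, then $f/p$ tends to $0$ at both ends and vanishes by the
maximum principle. If $j=1$, the flux of $p^2\nabla(f/p)$ through the
spheres $t=\mbox{const}$ is constant. It has to be $0$ since $f/p$ is
bounded, and so $f/p$ is constant.
\end{proof}

We denote by $Z:=r^{-d}\,\xi_1$ the Jacobi field generated by the
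translations along the first coordinate axis.

\begin{lemma}
\label{le:int}
For all $b,\gamma\in\R$,
\[
\int_{C_d}Z^2=\frac{2\,T_d\,|S^{d-1}|}{d},\qquad
\int_{C_d}Z\;{\mathbb L}_{C_d}\big((b+\gamma t)\,\xi_1\,N_t\big)=-2\,\gamma\,T_d\,|S^{d-1}| .
\]
\end{lemma}

\begin{proof}
Put $\omega=\xi/r$. On each half of $C_d$ the volume element is
$r^{2d-2}(r^{2d-2}-1)^{-1/2}\,dr\,d\omega$, and $Z=r^{1-d}\omega_1$.
Since $\int\omega_1^2\,d\omega=|S^{d-1}|/d$, the first formula follows.

The function $\psi=(b+\gamma t)\,\xi_1N_t$ is equal to
$a_\pm\,r\,\omega_1+{\mathcal O}(r^{3-d})$ at the upper and lower ends,
where $a_\pm=\mp(b\pm\gamma T_d)$. By Green's formula, the second
integral is the sum over the two ends of the limit of
\[
\int_{S^{d-1}}(Z\,\partial_r\psi-\psi\,\partial_rZ)\,r^{d-1}\,d\omega ,
\]
which is $a_\pm\,|S^{d-1}|$. Finally $a_++a_-=-2\gamma T_d$.
\end{proof}

\section{A stack of catenoids joined along an orbit}

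Points of $\R^{n+1}$ are written $(x,x_{n+1})$, and $O(n)$ acts on the
variable $x$.

\begin{definition}
Let $G\subset O(n)$ be a compact group and let $Y\subset S^{n-1}$ be a
connected orbit of $G$, of dimension $k$. We say that $Y$ is admissible
if $1\leq k\leq n-3$ and if, for $y\in Y$, the only vectors of the
normal space $N_yY\subset\R^n$ fixed by the isotropy group $G_y$ are the
multiples of $y$.
\end{definition}

We will use two examples.
\begin{enumerate}
\item[(1)] The round sphere $S^k\subset\R^{k+1}\times\{0\}$, with
$1 \leq k \leq n-3$ and $G=O(k+1)\times O(n-k-1)$.
\item[(2)] The Veronese projective plane, when $n\geq5$. Identify $\R^5$
with the space of trace free symmetric $3\times3$ matrices, on which
$SO(3)$ acts by conjugation. Let $G=SO(3)\times O(n-5)$ and let $Y$ be
the orbit of $y=\mbox{diag}(1,1,-2)/\sqrt6$. The normal space is the sum
of $\R\,y$, of the plane of trace free symmetric $2\times 2$ matrices and
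of $\R^{n-5}$. The isotropy group fixes no nonzero vector in the last
two summands.
\end{enumerate}

From now on $Y$ is a fixed admissible orbit, and
\[
m:=n-k\geq3,\qquad T:=T_m .
\]
Admissibility has two immediate consequences. First, a vector fixed by
$G$ is normal to $Y$ and hence is a multiple of $y$. Since $k\geq1$, the
group $G$ fixes no nonzero vector of $\R^n$. Second, the mean curvature
vector of $Y$ in $\R^n$ is fixed by $G_y$, hence is equal to $-k\,y$.

Fix $s_0\in(0,\frac18)$ such that $x=y+v$, with $y \in Y$, $v\in N_yY$
and $|v|<4s_0$, are tubular coordinates about $Y$. In these coordinates
the Lebesgue measure is $\Theta\,dv\,dy$, where
\begin{equation}
\label{eq:theta}
\log\Theta=k\,v\cdot y+{\mathcal O}(|v|^2).
\end{equation}
We identify $N_yY$ with $\R^m$ in such a way that $y$ is the first
vector of the basis. We also fix a smooth function $\chi$ with values in
$[0,1]$, equal to $1$ on $[0,s_0]$ and to $0$ on $[2s_0,\infty)$.

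\medskip

\noindent{\bf The stack.} Let $\e>0$ be small, $\eta:=\e^{1/(n-1)}$ and
$J\geq2$. We consider hypersurfaces $P_1,\ldots,P_J$, ordered from
bottom to top. Each is a vertical translate of $\eta\,C_n$, except that
$P_J$ is allowed to be a horizontal hyperplane. For $1\leq j\leq J-1$,
we set $\sigma_j=2$ if $P_{j+1}$ is a catenoid and $\sigma_j=1$
otherwise. We place the lowest asymptotic hyperplane of $P_{j+1}$ at
distance $\e\,h_j$ above the highest asymptotic hyperplane of $P_j$, where
\begin{equation}
\label{eq:range}
h_j\in[\,h_j^0/2,\,2h_j^0\,],\qquad
h_j^0:=\sigma_j\left(\frac mk-\frac1{n-2}\right)>0 .
\end{equation}
In what follows, all constants are independent of $\e$, of $J$ and of
$h=(h_1,\ldots,h_{J-1})$, and the same uniformity holds for the symbols
${\mathcal O}$ and $o$. We drop the index $j$ when a single gap is
under consideration.

Over $\frac12\leq|x|\leq2$, the upper sheet of $P_j$ and the lower sheet
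of $P_{j+1}$ are the graphs of two radial functions $u^-<u^+$, all of
whose derivatives are ${\mathcal O}(\e)$. We write
\[
\bar u:=\frac{u^++u^-}{2},\qquad u^+-u^-=\e\,g .
\]
By the expansion of $w_n$, we have in the ${\mathcal C}^\infty$ topology
\begin{equation}
\label{eq:gap}
g=h_j+\frac{\sigma_j}{n-2}\,|x|^{2-n}+{\mathcal O}(\e^2).
\end{equation}
We regard $\bar u$ and $g$ as functions of either $x$ or $|x|$.

\medskip

\noindent{\bf The necks.} Set $c:=\e\,g(1)/(2T)$, a number comparable to
$\e$. On $C_m$ we define
\[
\tau:=\pm\big(T-\chi(cr)\,w_m(r)\big)\qquad\mbox{when}\quad\pm t\geq0 .
\]
Thus $\tau=t$ for $cr\leq s_0$ and $\tau=\pm T$ for $cr\geq2s_0$. We
remove from the graphs of $u^\pm$ the parts which lie over $|v|<3s_0$,
and we replace them by the hypersurface parameterized by
\begin{equation}
\label{eq:neck}
(y,\xi,t)\longmapsto\left(x,\;\bar u(x)+c\,\frac{g(x)}{g(1)}\,\tau\right),
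\qquad x=y+c\,\xi ,
\end{equation}
where $y\in Y$, $(\xi,t)\in C_m\subset N_yY\times\R$ and $cr<3s_0$. This
neck lies between the two graphs and agrees with them when $cr\geq2s_0$.

Doing this in each gap, we get a smooth, connected, properly embedded,
$G$-invariant hypersurface $\tilde M=\tilde M(\e,h)$. All the gaps lie
on the same side of $\tilde M$, and we choose the unit normal $N$
pointing to this side. We denote by $H=-\mbox{div}\,N$ the mean
curvature and by ${\mathbb L}=\Delta+|A|^2$ the Jacobi operator. A
$G$-invariant function on a neck will be identified with a
$G_y$-invariant function on $C_m\cap\{cr<3s_0\}$.

\medskip

\noindent{\bf Weighted spaces.} We define $\varrho:=c\,r$ on the necks.
Away from the necks, we set $\varrho:=|x|$ on the catenoids and
$\varrho:=1+|x|$ on the hyperplane, if there is one. Thus
$\varrho\geq\e/C$.

There is a constant $\kappa>0$ such that the intrinsic ball $B_p$ of
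center $p$ and radius $\kappa\varrho(p)$, once dilated by
$1/\varrho(p)$, is a graph with uniformly bounded derivatives of each
order. Moreover, if $\tilde M$ is dilated by $1/\e$ about any of its
points, the possible limits as $\e$ tends to $0$ are a hyperplane, a
pair of distinct parallel hyperplanes and a dilated copy of
$C_m\times\R^k$. Consequently,
\begin{equation}
\label{eq:reach}
\tilde M \mbox{ has an embedded tubular neighborhood of width } \e/C .
\end{equation}

\begin{definition}
Fix $\alpha\in(0,1)$. The space ${\mathcal C}^{\ell,\alpha}_\nu$ consists
of the $G$-invariant functions on $\tilde M$ for which
\[
\|\phi\|_{\ell,\nu}:=\sup_{p\in\tilde M}\;\varrho(p)^{\nu}\,\|\phi\|_{{\mathcal C}^{\ell,\alpha}(B_p)}
\]
is finite, the H\"older norm being computed after dilation by $1/\varrho(p)$.
\end{definition}

Throughout the paper $\delta:=1/4$. What matters is that $0<\delta<m-2$
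and $\delta<1/2$. The next result is proved in the Appendix.

\begin{proposition}
\label{pr:neck}
The function $H$ is supported in the necks and
\begin{equation}
\label{eq:H}
\|H\|_{0,2+\delta}\leq C\,\e^2 .
\end{equation}
On the $j$-th neck, any $G$-invariant function $\phi$ satisfies
\begin{equation}
\label{eq:L}
|c^2\,{\mathbb L}\,\phi-{\mathbb L}_{C_m}\phi|\leq
\frac{C\,\e}{r}\,\left(|\phi|+r\,|\nabla\phi|+r^2\,|\nabla^2\phi|\right),
\end{equation}
where the derivatives are taken on $C_m$. Finally, as $\e$ tends to $0$,
\begin{equation}
\label{eq:force}
\int_{C_m}\chi(cr)\,Z\,H=-2\,T\,|S^{m-1}|\,F_j(h_j)+o(1),
\end{equation}
where
\[
F_j(s):=\frac km-\frac{\sigma_j}{s+\frac{\sigma_j}{n-2}} .
\]
\end{proposition}

Note that $F_j$ is increasing and vanishes at $h_j^0$.

\section{The Jacobi operator about the approximate solution}

Let $\theta\geq0$ be a smooth function of $r$, equal to $1$ near $r=1$
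and to $0$ for $r\geq2$. We define $\zeta_j$ to be
$c^{-2-\delta}\,\theta\,Z$ on the $j$-th neck and $0$ elsewhere. These
functions have disjoint supports and are uniformly bounded in
${\mathcal C}^{0,\alpha}_{2+\delta}$. For a $G$-invariant function $f$,
we set
\[
\Pi_j f:=c^{2+\delta}\int_{C_m}\chi(cr)\,Z\,f ,
\]
the integral being taken on the $j$-th neck. Then $\Pi_j\zeta_i=0$ for
$i\neq j$, and $\Pi_j\zeta_j=\kappa_0:=\int_{C_m}\theta\,Z^2>0$.

\begin{lemma}
\label{le:proj}
We have
\[
|\Pi_jf|\leq C\,\|f\|_{0,2+\delta}\qquad\mbox{and}\qquad
|\Pi_j{\mathbb L}\,\phi|\leq C\,\e\,\|\phi\|_{2,\delta}.
\]
\end{lemma}

\begin{proof}
We have $|Z|\leq r^{1-m}$, while the volume element of $C_m$ behaves
like $r^{m-1}dr\,d\omega$ at infinity. The first estimate thus follows
from the convergence of $\int^\infty r^{-2-\delta}dr$.

For the second one, assume that $\|\phi\|_{2,\delta}=1$ and set
$\hat\phi=c^\delta\phi$. Then
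$|\hat\phi|+r|\nabla\hat\phi|+r^2|\nabla^2\hat\phi|\leq C\,r^{-\delta}$,
and an integration by parts gives
\[
\Pi_j{\mathbb L}\,\phi=\int_{C_m}\hat\phi\;{\mathbb L}_{C_m}(\chi Z)
+\int_{C_m}\chi\,Z\,(c^2\,{\mathbb L}-{\mathbb L}_{C_m})\,\hat\phi .
\]
The function ${\mathbb L}_{C_m}(\chi Z)$ is supported where $r$ is
comparable to $1/\e$, and is ${\mathcal O}(r^{-m-1})$ there. So the first
integral is ${\mathcal O}(\e^{1+\delta})$. By (\ref{eq:L}), the second
one is bounded by $C\,\e\int_1^\infty r^{-1-\delta}dr$.
\end{proof}

\begin{proposition}
\label{pr:inv}
There are $\e_0>0$ and $C>0$ with the following property. For
$\e<\e_0$ and $f\in{\mathcal C}^{0,\alpha}_{2+\delta}$, there is a unique
pair $(\phi,\lambda)\in{\mathcal C}^{2,\alpha}_\delta\times\R^{J-1}$ such
that
\begin{equation}
\label{eq:lin}
{\mathbb L}\,\phi=f+\sum_j\lambda_j\,\zeta_j
\qquad\mbox{and}\qquad
\int_{C_m}\theta\,Z\,\phi=0\quad\mbox{on each neck.}
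\end{equation}
Moreover $\|\phi\|_{2,\delta}+\max_j|\lambda_j|\leq C\,\|f\|_{0,2+\delta}$.
\end{proposition}

\begin{proof}
{\bf Step 1.} We first prove the estimate for any solution of
(\ref{eq:lin}). Applying $\Pi_j$ to the equation and using
Lemma~\ref{le:proj}, we get
\begin{equation}
\label{eq:lambda}
\max_j|\lambda_j|\leq C\,\|f\|_{0,2+\delta}+C\,\e\,\|\phi\|_{2,\delta}.
\end{equation}
If the estimate were false, there would be a sequence $\e_i\to0$, with
arbitrary values of $J$ and $h$, and solutions such that
$\|\phi_i\|_{2,\delta}=1$ and $\|f_i\|_{0,2+\delta}\to0$. By
(\ref{eq:lambda}), $\|{\mathbb L}\,\phi_i\|_{0,2+\delta}\to0$. Schauder
estimates on the balls $B_p$ then provide points $p_i$ such that
$\varrho(p_i)^\delta|\phi_i(p_i)|$ stays bounded away from $0$.

We dilate the hypersurface by $1/\varrho(p_i)$ and we multiply $\phi_i$
by $\varrho(p_i)^\delta$. Along a subsequence, the resulting functions
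converge in ${\mathcal C}^2$ on compact sets to a function $\phi\neq0$,
and one of the following cases occurs.

\medskip

(i) The point $p_i$ lies on a neck and $r(p_i)$ is bounded. By
(\ref{eq:L}), $\phi$ is a Jacobi field on $C_m$ with
$|\phi|\leq C\,r^{-\delta}$. By Lemma~\ref{le:jac},
$\phi=r^{-m}\,\xi\cdot a$. Since $\phi$ is $G_y$-invariant and $Y$ is
admissible, $\phi$ is a multiple of $Z$. The orthogonality condition in
(\ref{eq:lin}) passes to the limit and gives $\phi=0$.

\medskip

(ii) The point $p_i$ lies on a neck, $r(p_i)\to\infty$ and
$\varrho(p_i)\to0$. By (\ref{eq:L}), $\phi$ is harmonic on
$\R^m-\{0\}$, and $|\phi|\leq C\,|\xi|^{-\delta}$. The singularity is
removable since $\delta<m-2$, and $\phi=0$ since $\delta>0$.

\medskip

(iii) The point $p_i$ lies on one of the catenoids and $|x(p_i)|/\eta$
is bounded. Then $\phi$ is a $G$-invariant Jacobi field on $C_n$ which
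tends to $0$ at both ends. As $G$ fixes no nonzero vector,
Lemma~\ref{le:jac} gives $\phi=0$.

\medskip

(iv) The sequence $\varrho(p_i)$ has a finite positive limit. Up to a
dilation, $\phi$ is harmonic on $\R^n-(Y\cup\{0\})$ and tends to $0$ at
infinity. It is bounded by a constant times the distance to $Y\cup\{0\}$
raised to the power $-\delta$. The Newtonian potentials of $Y$ and of
$\{0\}$ blow up like the powers $2-m$ and $2-n$ of the distance, which is
faster. Using small multiples of these potentials as barriers, we get
$\phi=0$.

\medskip

(v) Either $|x(p_i)|\to\infty$, or $p_i$ lies on one of the catenoids
with $|x(p_i)|\to0$ and $|x(p_i)|/\eta\to\infty$. Then $\phi$ is harmonic
on $\R^n-\{0\}$ with $|\phi|\leq C\,|x|^{-\delta}$, and $\phi=0$ as in (ii).

\medskip

Each case is contradictory, so the estimate holds.

\medskip

{\bf Step 2.} For fixed $\e$ and $J$, the manifold $\tilde M$ has
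finitely many ends, all asymptotically Euclidean. Since $0<\delta<n-2$,
its Laplacian is an isomorphism from ${\mathcal C}^{2,\alpha}_\delta$ onto
${\mathcal C}^{0,\alpha}_{2+\delta}$, see \cite[Section 9]{LP}.
Multiplication by $|A|^2={\mathcal O}(|x|^{-2n})$ is a compact operator
between these spaces. In (\ref{eq:lin}) we have added $J-1$ unknowns and
$J-1$ conditions, so the problem is Fredholm of index $0$. It is
injective by Step 1, hence uniquely solvable.
\end{proof}

\section{A family of perturbed hypersurfaces and the balancing condition}

The mean curvature of the normal graph of $\phi$ over $\tilde M$ can be
written
\[
H+{\mathbb L}\,\phi+Q(\phi),
\]
where $Q$ vanishes to second order at $0$. After dilation by
$1/\varrho(p)$, the ball $B_p$ has bounded geometry and the graphing
function has ${\mathcal C}^{2,\alpha}$ norm at most
$\varrho(p)^{-1-\delta}\|\phi\|_{2,\delta}$. Since $\varrho\geq\e/C$, it
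follows that
\begin{equation}
\label{eq:Q}
\|Q(\phi)-Q(\phi')\|_{0,2+\delta}\leq C\,\e^{-1-\delta}\,
\big(\|\phi\|_{2,\delta}+\|\phi'\|_{2,\delta}\big)\,\|\phi-\phi'\|_{2,\delta},
\end{equation}
provided $\e^{-1-\delta}(\|\phi\|_{2,\delta}+\|\phi'\|_{2,\delta})$ is
small enough.

\begin{proposition}
\label{pr:exist}
There are $\e_1>0$ and $C>0$ such that, for all $\e<\e_1$, all $J\geq2$
and both choices of $P_J$, one can find $h$ satisfying (\ref{eq:range})
and a function $\phi$ with $\|\phi\|_{2,\delta}\leq C\,\e^2$ whose normal
graph over $\tilde M(\e,h)$ is a properly embedded minimal hypersurface
of finite total curvature.
\end{proposition}

\begin{proof}
{\bf Step 1.} Let ${\mathcal G}f$ denote the function $\phi$ given by
Proposition~\ref{pr:inv}. By (\ref{eq:H}) and (\ref{eq:Q}), the map
\[
\phi\longmapsto-{\mathcal G}\,\big(H+Q(\phi)\big)
\]
sends a ball of radius $C\e^2$ in ${\mathcal C}^{2,\alpha}_\delta$ into
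itself, with Lipschitz constant ${\mathcal O}(\e^{1-\delta})$. For $\e$
small enough, it has a unique fixed point in this ball, which satisfies
\begin{equation}
\label{eq:nl}
H+{\mathbb L}\,\phi+Q(\phi)=\sum_j\lambda_j(h)\,\zeta_j .
\end{equation}
For fixed $\e$ and $J$, the hypersurfaces $\tilde M(\e,h)$ can be
identified by $G$-equivariant diffeomorphisms which depend smoothly on
$h$ and are vertical translations away from the necks. All the operators
involved then depend continuously on $h$. So do the fixed point and the
numbers $\lambda_j(h)$.

\medskip

{\bf Step 2.} We apply $\Pi_j$ to (\ref{eq:nl}). By Lemma~\ref{le:proj}
and (\ref{eq:Q}),
\[
|\Pi_j{\mathbb L}\,\phi|\leq C\,\e^3\qquad\mbox{and}\qquad
|\Pi_jQ(\phi)|\leq C\,\e^{3-\delta}.
\]
Both quantities are $o(\e^{2+\delta})$ because $\delta<1/2$. Hence
(\ref{eq:force}) gives
\[
\kappa_0\,\lambda_j(h)=c^{2+\delta}\,\big(-2\,T\,|S^{m-1}|\,F_j(h_j)+o(1)\big).
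\]
For $\e$ small enough, independently of $J$, the function $\lambda_j$ is
therefore positive on the face $h_j=h_j^0/2$ of the box (\ref{eq:range})
and negative on the face $h_j=2h_j^0$. By the Poincar\'e--Miranda
theorem, all the $\lambda_j$ vanish at some point $h$ of the box. For
this value of $h$ the graph of $\phi$ is minimal, and it is smooth by
elliptic regularity.

\medskip

{\bf Step 3.} We have $|\phi|\leq C\,\e^{2-\delta}$, so the graph is
embedded thanks to (\ref{eq:reach}). It is proper since $\phi$ is
bounded. On each end, $\phi={\mathcal O}(|x|^{-\delta})$ and the second
fundamental form of the graph is ${\mathcal O}(|x|^{-2-\delta})$. Each
end is thus asymptotic to a horizontal hyperplane, and $\int|A|^n$ is
finite.
\end{proof}

\section{The topology and the proof of the main results}

Let $E(Y)$ be the complement of an open tubular neighborhood of $Y$ in
$S^n=\R^n\cup\{\infty\}$, and let $D(Y)$ be the closed manifold obtained
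by doubling $E(Y)$ along its boundary.

\begin{lemma}
\label{le:top}
The hypersurface given by Proposition~\ref{pr:exist} has $2J$ ends if
$P_J$ is a catenoid and $2J-1$ ends otherwise. Its compactification is a
connected sum of $J-1$ copies of $D(Y)$.
\end{lemma}

\begin{proof}
The hypersurface is diffeomorphic to $\tilde M$, whose ends are those of
$P_1,\ldots,P_J$. Cut each catenoid along its waist and add the points
at infinity. The lower half of $P_1$ becomes a disk, and so does the
upper half of $P_J$ if $P_J$ is a catenoid. Each of the other pieces
consists of two facing sheets joined by a neck. It is a copy of $D(Y)$
from which a small ball about the origin has been removed on each
catenoidal sheet. Gluing the pieces back along the waists produces the
connected sum.
\end{proof}

\begin{lemma}
\label{le:D}
The manifold $D(Y)$ is simply connected. If $Y$ is the Veronese
projective plane, it is a rational homology sphere.
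\end{lemma}

\begin{proof}
Since $Y$ has codimension at least $3$, the manifold $E=E(Y)$ is simply
connected by general position. Its boundary is connected, so the first
assertion follows from van Kampen's theorem.

If $Y$ is a projective plane, Alexander duality gives
\[
\tilde H_i(E;\Q)\cong\tilde H^{n-i-1}(Y;\Q)=0\qquad\mbox{for all } i .
\]
By excision and Lefschetz duality,
\[
\tilde H_i(D(Y);\Q)\cong H_i(D(Y),E;\Q)\cong H_i(E,\partial E;\Q)\cong H^{n-i}(E;\Q),
\]
which is $\Q$ for $i=n$ and $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
Let $Y$ be the Veronese projective plane. Given $q\geq3$, take
$J=\lceil q/2\rceil$, and let $P_J$ be a hyperplane when $q$ is odd. A
connected sum of simply connected rational homology spheres is again
one. Hence (i) follows from Proposition~\ref{pr:exist} and
Lemmas~\ref{le:top} and~\ref{le:D}.

To prove (ii), we fix $\e<\e_1$, we use only catenoids and we let $J$
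tend to infinity. We normalize the solutions by a vertical translation
so that either $P_1$ or $P_{\lceil J/2\rceil}$ is centered at the origin.
The parameters $h_j$ stay in a compact interval, and the bound on $\phi$
does not depend on $J$. By a diagonal argument, a subsequence converges
in ${\mathcal C}^2$ on compact sets to a minimal hypersurface $M$. It is
a normal graph, with $|\phi|\leq C\,\e^{2-\delta}$, over a stack indexed
by ${\mathbb N}$ in the first case and by ${\mathbb Z}$ in the second.
Such a stack still satisfies (\ref{eq:reach}), and each of its catenoids
occupies a slab of the same height $2\eta T_n$. Hence $M$ is properly
embedded.

The ends of $M$ are the planar ends of the catenoids, together with one
end for each direction in which the stack is infinite. The latter are
the limit ends, and there are one or two of them.

Finally, cutting along waists shows that $M$ is an increasing union of
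open sets, each diffeomorphic to a finite connected sum of copies of
$D(Y)$ with finitely many points removed. These sets are simply
connected and have no rational homology in degrees $0<i<n-1$. The same
is therefore true of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Repeat the previous proof with $n=4$ and with $Y$ a round circle, using
only the first assertion of Lemma~\ref{le:D}. In this case
$E(Y)=D^2\times S^2$ and $D(Y)=S^2\times S^2$.
\end{proof}

\section{Appendix}

We prove Proposition~\ref{pr:neck}. Away from the necks, $\tilde M$
coincides with the minimal hypersurfaces $P_j$, so $H$ vanishes there.

\medskip

A neck is locally a level set of a function of $|x|$, $|v|$ and
$x_{n+1}$. At the point $y+v$, the gradients of $|x|$ and $|v|$ belong to
$N_yY$. Hence the normal $N$ is tangent to the fiber $N_yY\times\R$.
Computing its divergence in tubular coordinates, we find
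\begin{equation}
\label{eq:fiber}
H=H_{\rm fib}-N\cdot\nabla\log\Theta ,
\end{equation}
where $H_{\rm fib}$ is the mean curvature of the section of the neck by
the fiber.

\medskip

\noindent{\bf The region where $r$ is bounded.} Set $b:=\bar u'(1)/c$,
which is bounded, and $\gamma:=g'(1)/g(1)$. Since
$|y+c\,\xi|=1+c\,\xi_1+{\mathcal O}(\e^2)$, formula (\ref{eq:neck}) shows
that the section, translated and dilated by $1/c$, is obtained from
$C_m$ by the vertical displacement
\[
c\,(b+\gamma t)\,\xi_1+{\mathcal O}(\e^2).
\]
As $C_m$ is minimal, only the normal component of this displacement
affects the mean curvature to first order. Using (\ref{eq:theta}) and
(\ref{eq:fiber}), we obtain, smoothly on compact subsets of $C_m$,
\begin{equation}
\label{eq:first}
H={\mathbb L}_{C_m}\big((b+\gamma t)\,\xi_1\,N_t\big)-k\,Z+{\mathcal O}(\e).
\end{equation}

\medskip

\noindent{\bf The region where $r\geq2$.} Here the neck consists of the
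graphs of $u^\pm+\psi$, where
\[
\psi=\mu\,\psi_0,\qquad\psi_0=\mp c\,w_m(|v|/c),\qquad
\mu=\chi(|v|)\,\frac{g(x)}{g(1)} .
\]
The function $\mu$ has bounded derivatives and
$\mu-1={\mathcal O}(|v|)$. Therefore, for $i \geq 0$,
\[
\nabla^i\psi_0={\mathcal O}(|v|^{1-i}\,r^{1-m}),\qquad
\nabla^i(\psi-\psi_0)={\mathcal O}(|v|^{2-i}\,r^{1-m}).
\]
Let ${\mathcal M}(u)=\mbox{div}\,(\nabla u/\sqrt{1+|\nabla u|^2})$. The
sections of the graph of $\psi_0$ are pieces of catenoids, so
(\ref{eq:fiber}) gives ${\mathcal M}(\psi_0)={\mathcal O}(r^{1-m})$. The
bounds on $\psi-\psi_0$ then give
${\mathcal M}(\psi)={\mathcal O}(r^{1-m})$.

Next, ${\mathcal M}(u)$ is linear in $\nabla^2u$, with coefficients which
are smooth functions of $\nabla u$, and ${\mathcal M}(u^\pm)=0$. Hence
\[
|{\mathcal M}(u^\pm+\psi)-{\mathcal M}(\psi)|\leq
C\,\big(|\nabla u^\pm|\,|\nabla^2\psi|+|\nabla\psi|\,|\nabla^2u^\pm|\big)
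\leq C\,r^{1-m},
\]
where we have used $\e\leq C\,|v|$. Together with (\ref{eq:first}), this
proves that on the whole neck
\begin{equation}
\label{eq:decay}
|H|\leq C\,r^{1-m}=C\,(c/\varrho)^{m-1}.
\end{equation}
Differentiating the same expressions gives the same bound for
$\varrho\,|\nabla H|$.

\medskip

\noindent{\bf Proof of (\ref{eq:H}) and (\ref{eq:force}).} By
(\ref{eq:decay}), $\varrho^{2+\delta}|H|\leq C\,c^{m-1}\varrho^{3+\delta-m}$
for $c\leq\varrho\leq3s_0$. This is ${\mathcal O}(\e^2)$ if $m=3$ and
${\mathcal O}(\e^{2+\delta})$ if $m\geq4$, which proves (\ref{eq:H}).

Also by (\ref{eq:decay}), the part of the integral in (\ref{eq:force})
where $r\geq R$ is bounded by $C\int_R^\infty r^{1-m}dr$, which is small
for large $R$ since $m\geq3$. We can therefore use (\ref{eq:first}) and
Lemma~\ref{le:int} to get
\[
\int_{C_m}\chi(cr)\,Z\,H=-2\,T\,|S^{m-1}|\left(\gamma+\frac km\right)+o(1).
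\]
By (\ref{eq:gap}), $\gamma+k/m=F_j(h_j)+{\mathcal O}(\e^2)$. This proves
(\ref{eq:force}).

\medskip

\noindent{\bf Proof of (\ref{eq:L}).} Trivialize the normal bundle of $Y$
near $y$ by means of a local section of the map $G\to Y$. In the
resulting coordinates, a $G$-invariant function on the neck does not
depend on the base point.

After dilation by $1/c$, the metric of $\R^n$ in these coordinates
differs from the product metric by ${\mathcal O}(\e r)$, and its first
derivatives are ${\mathcal O}(\e)$. The above expansions of the height
function show that the same estimates hold for the difference between
the induced metric of the dilated neck and that of $C_m\times\R^k$. They
also show that the two second fundamental forms differ by
${\mathcal O}(\e)$.

Hence the coefficients of $c^2\,{\mathbb L}-{\mathbb L}_{C_m}$ are
${\mathcal O}(\e r)$ for the terms of order $2$, ${\mathcal O}(\e)$ for
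those of order $1$, and ${\mathcal O}(\e\,r^{-m}+\e^2)$ for the term of
order $0$. Since $r\leq C/\e$ on the neck, (\ref{eq:L}) follows.
\hfill$\Box$

\end{document}
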